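\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{sectsty}
\usepackage{hyperref}
\allsectionsfont{\sffamily}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{MainLemma}{Main Lemma}
\newtheorem*{RepOrder}{Theorem \ref{Order}}
\newtheorem*{RepUpper}{Theorem \ref{Upper}}
\newtheorem*{RepLower}{Theorem \ref{Lower}}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\card}[1]{\left|#1\right|}
\newcommand{\size}[1]{\left\Vert#1\right\Vert}
\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor#1\right\rfloor}
\newcommand{\func}[3]{#1\colon #2 \rightarrow #3}
\newcommand{\parens}[1]{\left( #1 \right)}
\newcommand{\DefinedAs}{\mathrel{\mathop:}=}
\newcommand{\sm}{\smallsetminus}
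\newcommand{\pnt}{\operatorname{pnt}}
\newcommand{\pres}{\operatorname{pres}}
\newcommand{\sel}{\operatorname{sel}}

\begin{document}
\title{Painting bipartite graphs from lists of size $O\bigl(\sqrt{\Delta/\ln\Delta}\,\bigr)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kierstead and Rabern turned large independent sets into online list colorings by way of a Hall-type inequality. We give a weighted form of their argument in which every edge can be used many times. With it we prove that every bipartite graph with maximum degree $\Delta$ is online $O(\sqrt{\Delta/\ln\Delta})$-choosable, and that the same holds for $r$-colorable graphs for each fixed $r$. The upper bounds in the literature are linear in $\Delta$. Finally, we construct bipartite graphs that need lists of order $\sqrt{\Delta/\ln\Delta}$. This determines the largest online choice number (paint number) in each of these classes up to a constant factor.
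\end{abstract}

\section{Introduction}
In \cite{KR}, building on a lemma of Kostochka and Yancey \cite{KY}, Kierstead and Rabern showed that one independent set meeting many edges is enough to produce an online list coloring of some induced subgraph. Their argument has two steps. First, an extremal choice turns an inequality about an independent set into a Hall-type inequality for all sets of vertices. Second, that inequality is used to compensate, along an edge, each vertex that is refused a color. Every edge pays once, in a direction fixed in advance, so on a $\Delta$-regular graph the method needs lists of size more than $\Delta/2$. Our Main Lemma keeps both steps, but lets an edge pay many times and in both directions. We begin with the definitions needed to state it.

Graphs are finite and simple. Let $G=(V,E)$ be a graph. For a function $\pi$ on vertices and $X\subseteq V$, put $\pi(X)\DefinedAs\sum_{v\in X}\pi(v)$. For a function $c$ on edges and disjoint $X,Y\subseteq V$, let $\size{X}_c$ be the sum of $c$ over the edges inside $X$, and let $\size{X,Y}_c$ be its sum over the edges between $X$ and $Y$. Matrices are real and indexed by $V$, and $I_X$ is the diagonal matrix with ones on $X$ and zeros elsewhere.

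Online list coloring, due to Schauz \cite{Schauz} and Zhu \cite{Zhu}, is a game on $G$. In each round Lister \emph{presents} a nonempty set $S$ of uncolored vertices, and Painter colors an independent subset of $S$. The graph is \emph{online $k$-choosable} if Painter can ensure that no vertex is still uncolored after $k$ rounds in which it was presented. The least such $k$ is the \emph{online choice number}, or \emph{paint number}, $\chi_{OL}(G)$. Ordinary list coloring is the case in which Lister announces all of his sets in advance, one for each color.

We measure the supply of large independent sets by the fractional chromatic number. For $r\ge1$, we have $\chi_f(G)\le r$ exactly when there is a random independent set $J$ with
\begin{equation}\label{J}
\Pr(v\in J)=\frac1r\qquad\text{for all }v\in V.
\end{equation}
If $G$ is $r$-colorable, then a uniformly random color class will do.

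Given $\func{s}{S}{(0,\infty)}$, a set $T\subseteq S$ is \emph{$s$-sparse} if it can be ordered so that, for each $v\in T$, the sum of $s$ over the earlier neighbors of $v$ in $T$ is at most $1$. A \emph{ledger} is a symmetric positive semidefinite matrix with no positive entry off the diagonal. Sparse sets will play the part that kernels play in \cite{KR}, and a ledger will replace the orientation.

\begin{MainLemma}
Let $G=(V,E)$ be a graph with $\chi_f(G)\le r$, let $S\subseteq V$ and let $\func{s}{S}{(0,\infty)}$. If $Q$ is a ledger such that
\[
-Q_{uv}\ge2\sqrt{s(u)s(v)}\qquad\text{for every edge $uv$ of $G[S]$},
\]
then there is an $s$-sparse $T\subseteq S$ such that $Q-I_S+4rI_T$ is a ledger.
\end{MainLemma}

To see what the lemma does, suppose that instead of coloring, Painter only has to \emph{select} a $D$-degenerate subset of each presented set, and that selected vertices stay in play. Let $s$ be the constant $1/D$, and start with $Q$ equal to $2/D$ times the Laplacian matrix of $G$. The entries off the diagonal never change, so she can apply the Main Lemma in every round. A ledger has a nonnegative diagonal. Hence, if $v$ has been presented $\pres(v)$ times and selected $\sel(v)$ times, then
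\[
\pres(v)\le4r\sel(v)+\frac{2d(v)}{D}.
\]
So, apart from a delay of $2\Delta/D$ rounds, every vertex is selected at a rate that depends only on $r$. The square root in our results comes from balancing this delay against the number of selections that it takes to color a vertex.

The following function is our subject.

\begin{defn}
Let $\pnt_r(\Delta)$ be the maximum of $\chi_{OL}(G)$ over all $r$-colorable graphs $G$ with maximum degree at most $\Delta$.
\end{defn}

The kernel method gives $\pnt_2(\Delta)\le\ceil{\Delta/2}+1$; see \cite{AT,Schauz}. Bradshaw and Zeng took up the problem for general $r$ and proved the following with Alon--Tarsi orientations.

\begin{thm}[Bradshaw and Zeng \cite{BZ}]
For all $r$ and $\Delta$, we have $\pnt_r(\Delta)\le\parens{1-\frac{1}{4r+1}}\Delta+2$.
\end{thm}

We know of no sublinear upper bound in the literature, even for $r=2$. For ordinary list coloring of bipartite graphs there are bounds of order $\Delta/\ln\Delta$ (see \cite{BMS}), but their proofs need the lists in advance. In the other direction, complete bipartite graphs have choice number \cite{ERT} and online choice number \cite{DGK} asymptotic to $\log_2\Delta$. Alon and Krivelevich \cite{AK} conjectured that all bipartite graphs are $O(\ln\Delta)$-choosable. Yu and Yu \cite{YY} recently disproved this, and their examples give a lower bound that is still polylogarithmic in $\Delta$. We close the gap for the online problem.

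\begin{RepOrder}
For each fixed $r\ge2$, we have $\pnt_r(\Delta)=\Theta\parens{\sqrt{\Delta/\ln\Delta}}$.
\end{RepOrder}

\noindent The upper bound needs only a fractional coloring, and it allows $r$ to grow with $\Delta$.

\begin{RepUpper}
There is $\Delta_0$ such that the following holds whenever $\Delta\ge\Delta_0$ and $1\le r\le\Delta/(\ln\Delta)^{20}$. Every graph $G$ with maximum degree at most $\Delta$ and $\chi_f(G)\le r$ satisfies
\[
\chi_{OL}(G)\le3000\sqrt{\frac{r\ln(2r)\,\Delta}{\ln\Delta}}.
\]
\end{RepUpper}

\noindent The lower bound comes from a recursive construction.

\begin{RepLower}
For every $k\ge1$, there is a bipartite graph with maximum degree at most $54k^2\ln(4ek)$ that is not online $k$-choosable.
\end{RepLower}

We have not tried to optimize the constants, and we do not know the correct dependence on $r$. Section 2 proves the Main Lemma. Sections 3 and 4 adapt known probabilistic tools, credited there, to turn selections into colors. Section 5 assembles Painter's strategy, and the last section gives Lister's.

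\section{Proving the Main Lemma}

Fix a graph $G=(V,E)$ with $\chi_f(G)\le r$ and a set $S\subseteq V$. Given nonnegative weights $\pi$ on $S$ and $c$ on the edges of $G[S]$, call $T\subseteq S$ \emph{optimal} if it maximizes
\[
\Phi(T)\DefinedAs\pi(T)-\size{T}_c
\]
over all subsets of $S$. Obtaining sparse sets from such an extremal choice goes back to Lov\'asz \cite{Lovasz}. The second part of the next lemma is our Hall-type inequality. It holds because a heavy independent set could otherwise be exchanged into $T$.

\begin{lem}\label{Hall}
Every optimal set $T$ satisfies
\begin{enumerate}
\item $\size{\set{v},T\sm\set{v}}_c\le\pi(v)$ for all $v\in T$, and
\item $\pi(Y)\le r\,\pi(T\cap X)+\size{Y,S\sm X}_c$ for all $Y\subseteq X\subseteq S$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) says that $\Phi(T\sm\set{v})\le\Phi(T)$. For (2), take $J$ as in \eqref{J} and put $T'\DefinedAs(T\sm X)\cup(J\cap Y)$. Since $J\cap Y$ is independent and disjoint from $T\sm X$,
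\[
\EE\,\Phi(T')=\Phi(T\sm X)+\frac1r\parens{\pi(Y)-\size{Y,T\sm X}_c}.
\]
On the other hand, $\Phi(T')\le\Phi(T)\le\Phi(T\sm X)+\pi(T\cap X)$ for every value of $J$. Now (2) follows from $\size{Y,T\sm X}_c\le\size{Y,S\sm X}_c$.
\end{proof}

In \cite{KR} the Hall-type inequality is converted into an orientation. We convert ours into an inequality between quadratic forms by integrating over level sets, as in proofs of Cheeger's inequality. Taking $X$ and $Y$ at different levels avoids the usual loss from the Cauchy--Schwarz inequality.

\begin{lem}\label{Quadratic}
If $T$ is optimal, then every $\func{h}{S}{\IR}$ satisfies
\[
\sum_{v\in S}\pi(v)h(v)^2\le4r\sum_{v\in T}\pi(v)h(v)^2+\frac43\sum_{uv\in E(G[S])}c(uv)\parens{h(u)-h(v)}^2.
\]
\end{lem}
\begin{proof}
For $\tau>0$, apply Lemma \ref{Hall}(2) with $X\DefinedAs\set{v\in S:h(v)^2>\tau}$ and $Y\DefinedAs\set{v\in S:h(v)^2>4\tau}$, and integrate over $\tau\in(0,\infty)$. The integral of $\pi(Y)$ is $\frac14\sum_{v\in S}\pi(v)h(v)^2$, and the integral of $\pi(T\cap X)$ is $\sum_{v\in T}\pi(v)h(v)^2$. An edge $uv$ of $G[S]$ with $h(u)^2\le h(v)^2$ joins $Y$ to $S\sm X$ exactly when $h(u)^2\le\tau<h(v)^2/4$. These values of $\tau$ have measure at most $\frac13(h(u)-h(v))^2$, because
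\[
\frac{(h(u)-h(v))^2}{3}-\parens{\frac{h(v)^2}{4}-h(u)^2}=\frac{(4h(u)-h(v))^2}{12}\ge0.
\]
Multiplying the integrated inequality by $4$ proves the lemma.
\end{proof}

The weights will be read off from the ledger. For this we use a standard fact, known as the ground state representation.

\begin{lem}\label{Ground}
For every ledger $Q$ there is $\func{\varphi}{V}{(0,\infty)}$ such that all $z\in\IR^V$ satisfy
\[
z^{\mathsf T}Qz\ge\sum_{\set{u,v}}(-Q_{uv})\,\varphi(u)\varphi(v)\parens{\frac{z(u)}{\varphi(u)}-\frac{z(v)}{\varphi(v)}}^2,
\]
where the sum is over unordered pairs of distinct vertices.
\end{lem}
\begin{proof}
Write $Q$ as a direct sum of irreducible blocks. If $B$ is one of them and $\kappa$ is large, then $\kappa I-B$ is nonnegative and irreducible, so it has a positive eigenvector by the Perron--Frobenius Theorem. This is an eigenvector of $B$, and its eigenvalue is nonnegative since $B$ is positive semidefinite. Together these vectors form a positive $\varphi$ with $Q\varphi\ge0$ in every coordinate. Put $h(v)\DefinedAs z(v)/\varphi(v)$. Substituting $2h(u)h(v)=h(u)^2+h(v)^2-(h(u)-h(v))^2$ gives
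\[
z^{\mathsf T}Qz=\sum_{v\in V}\varphi(v)\,(Q\varphi)(v)\,h(v)^2+\sum_{\set{u,v}}(-Q_{uv})\,\varphi(u)\varphi(v)\parens{h(u)-h(v)}^2,
\]
and the first sum is nonnegative.
\end{proof}

\begin{proof}[Proof of Main Lemma]
Take $\varphi$ from Lemma \ref{Ground}. For the vertices and edges of $G[S]$, put
\[
\pi(v)\DefinedAs\varphi(v)^2\qquad\text{and}\qquad c(uv)\DefinedAs\min\set{\pi(u)s(v),\,\pi(v)s(u)}.
\]
Let $T$ be optimal, and order it so that $\pi/s$ is nonincreasing. If $u$ is an earlier neighbor of $v$ in $T$, then $c(uv)=\pi(v)s(u)$. So Lemma \ref{Hall}(1), divided by $\pi(v)$, shows that $T$ is $s$-sparse.

The minimum of two positive numbers is at most their geometric mean, so each edge $uv$ of $G[S]$ has
\[
2c(uv)\le2\sqrt{s(u)s(v)}\,\varphi(u)\varphi(v)\le(-Q_{uv})\,\varphi(u)\varphi(v).
\]
Let $z\in\IR^V$ and put $h\DefinedAs z/\varphi$. All terms of the sum in Lemma \ref{Ground} are nonnegative. Keeping those that come from edges of $G[S]$ and then using Lemma \ref{Quadratic}, we get
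\[
z^{\mathsf T}Qz\ge2\sum_{uv\in E(G[S])}c(uv)\parens{h(u)-h(v)}^2\ge\sum_{v\in S}z(v)^2-4r\sum_{v\in T}z(v)^2.
\]
Thus $Q-I_S+4rI_T$ is positive semidefinite. It agrees with $Q$ off the diagonal, so it is a ledger.
\end{proof}

\section{A local lemma for games}

Painter will imitate a random process, and she must avoid its rare local failures without knowing Lister's future moves. The tool for this is Shearer's form of the Lov\'asz Local Lemma \cite{Shearer}; see also Scott and Sokal \cite{SS}. Harvey, Srivastava and Vondr\'ak \cite{HSV} observed that random variables can be fixed one at a time while staying in Shearer's region. We prove the version that we need.

Let $\Gamma$ be a graph on $V$. For $\func{x}{V}{[0,\infty)}$ and $X\subseteq V$, put
\[
Z_X(x)\DefinedAs\sum_{A}\prod_{v\in A}(-x(v)),
\]
where $A$ runs over the subsets of $X$ that are independent in $\Gamma$, including the empty set. Call $x$ \emph{safe} if $Z_X(x)>0$ for all $X\subseteq V$. Writing $N_\Gamma[v]$ for the closed neighborhood of $v$, we have
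\begin{equation}\label{Recurrence}
Z_X(x)=Z_{X\sm\set{v}}(x)-x(v)Z_{X\sm N_\Gamma[v]}(x)\qquad\text{for }v\in X.
\end{equation}

\begin{lem}\label{Safe}
Let $\Gamma$ have maximum degree at most $d$, where $d\ge1$.
\begin{enumerate}
\item The constant function $\frac{1}{4d}$ is safe.
\item If $x$ is safe, then $x(v)<1$ for all $v\in V$.
\item Let $x$ be safe and let $B$ be a clique of $\Gamma$. Let $\func{x'}{V}{[0,\infty)}$ be a random function with finitely many possible values, such that $x'=x$ outside $B$ and $\EE\,x'(v)\le x(v)$ for all $v\in B$. Then $x'$ is safe with positive probability.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), we show by induction on $\card{X}$ that $Z_X\ge(1-\frac1{2d})Z_{X\sm\set{v}}>0$ for all $v\in X$, starting from $Z_\emptyset=1$. Deleting the neighbors of $v$ one at a time gives $Z_{X\sm\set{v}}\ge(1-\frac1{2d})^dZ_{X\sm N_\Gamma[v]}\ge\frac12Z_{X\sm N_\Gamma[v]}$, and then \eqref{Recurrence} completes the step. For (2), note that $Z_{\set{v}}(x)=1-x(v)$.

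Now consider (3). An independent set has at most one vertex in $B$, so
\[
Z_V(x')=Z_{V\sm B}(x)-\sum_{v\in B}x'(v)Z_{V\sm N_\Gamma[v]}(x).
\]
Hence $\EE\,Z_V(x')\ge Z_V(x)>0$. Fix a value of $x'$ that has positive probability and satisfies $Z_V(x')>0$. We claim that it is safe. For $\theta\in[0,1]$, let $x_\theta$ equal $\theta x'$ on $B$ and $x$ elsewhere. Then $x_0$ is safe, as $Z_X(x_0)=Z_{X\sm B}(x)$. Also $Z_V(x_\theta)$ is an affine function of $\theta$, so it is positive on $[0,1]$. If $x_1=x'$ is not safe, then there is a least $\theta$ for which $x_\theta$ is not safe, and $\theta>0$. By continuity $Z_X(x_\theta)\ge0$ for all $X$. So, by \eqref{Recurrence}, adding a vertex to $X$ never increases $Z_X(x_\theta)$. But then $Z_X(x_\theta)\ge Z_V(x_\theta)>0$ for all $X$, a contradiction.
\end{proof}

\section{Coloring inside sparse sets}

In this section, fix a graph $G=(V,E)$, a random independent set $J$ satisfying \eqref{J}, an integer $K\ge1$ and a real number $\beta\in(0,\frac12]$. For an ordered set $T\subseteq V$ and $v\in T$, let $N^-(v)$ and $N^+(v)$ be the sets of earlier and later neighbors of $v$ in $T$. For $\func{p}{T}{(0,\infty)}$, call the pair $(T,p)$ \emph{admissible} if every $v\in T$ satisfies
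\[
p(N^-(v))\le\frac K4\qquad\text{and}\qquad p(v)(2r)^{K-1}\le\beta.
\]

\subsection{One random sweep}

The following process colors each $v\in T$ with probability at least $p(v)/2$, although $p(N^-(v))$ may be much larger than $1$. Its update rule is Johansson's for locally colorable graphs \cite{Johansson} (see \cite{BGG}). Running such a rule along a degeneracy order is due to Martinsson and Steiner \cite{MS} for triangle-free graphs, and to Dhawan \cite{Dhawan} for locally colorable graphs.

A \emph{sweep} of an admissible pair $(T,p)$ starts with a weight $w(v)\DefinedAs p(v)$ and a counter $b(v)\DefinedAs0$ at each $v\in T$. It then visits the vertices of $T$ in order. The visit to $u$ does one of three things.
\begin{itemize}
\item With probability $1-2w(u)$, do nothing.
\item With probability $w(u)$, color $u$ and set $w(v)$ to $0$ for all $v\in N^+(u)$.
\item With probability $w(u)$, take a fresh sample of $J$. For each $v\in N^+(u)$, add $1$ to $b(v)$, and multiply $w(v)$ by $2r$ if $v\in J$ and by $0$ otherwise.
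\end{itemize}
The visit ends with a \emph{cleanup}, which sets $w(v)$ to $0$ for every $v$ with $b(v)\ge K$.

Between visits, each nonzero weight equals $p(v)(2r)^{b(v)}$ with $b(v)\le K-1$. So all weights are at most $\beta$, and the probabilities make sense. A vertex of weight $0$ is not colored in this sweep, so the colored vertices form an independent set. From the start of the visit to $v$ onward, $w(v)$ and $b(v)$ do not change.

To track the prospects of $v\in T$, let $R(v)$ be the set of vertices in $N^-(v)$ that have not yet been visited, and put
\[
g(v)\DefinedAs w(v)\bigl(K-b(v)-2w(R(v))\bigr)\qquad\text{and}\qquad y(v)\DefinedAs\frac{\max\set{g(v),0}}{K}.
\]

\begin{lem}\label{Sweep}
In a sweep of an admissible pair $(T,p)$, every $v\in T$ satisfies the following.
\begin{enumerate}
\item At the start, $y(v)\ge p(v)/2$.
\item Before and after each visit, $0\le y(v)\le w(v)\le\beta$.
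\item The visit to $u$ leaves $y(v)$ unchanged unless $u$ and $v$ are at distance at most $2$ in $G$.
\item Given the state before a visit, the visit does not decrease $y(v)$ in expectation.
\end{enumerate}
\end{lem}
\begin{proof}
Parts (1) and (2) follow from the definitions. For (3), the visit to $u$ changes $w$, $b$ and $R$ only at neighbors of $u$, while $y(v)$ depends only on their values at $v$ and its neighbors.

For (4), consider the visit to $u$. We may assume that $v$ comes after $u$, since otherwise $y(v)$ does not change. The cleanup cannot decrease $y(v)$: if $b(v)\ge K$, then $y(v)$ is already $0$, and otherwise $w(v)$ stays the same while $w(R(v))$ can only drop. Let primes denote values just before the cleanup, with $u$ counted as visited. As $y(v)$ is a convex nondecreasing function of $g(v)$, it is enough to show that $\EE\,g'(v)\ge g(v)$.

Every $z\in T$ has $\EE\,w'(z)=w(z)$, since $1-2w(u)+w(u)\cdot\frac1r\cdot2r=1$. If $v\notin N^+(u)$, then $w(v)$, $b(v)$ and $R(v)$ are unchanged, so $\EE\,g'(v)=g(v)$.

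Suppose $v\in N^+(u)$. Then $R'(v)=R(v)\sm\set{u}$, and
\begin{align*}
\EE\bigl[w'(v)(K-b'(v))\bigr]&=(1-2w(u))\,w(v)(K-b(v))+2w(u)\,w(v)(K-b(v)-1)\\
&=w(v)\bigl(K-b(v)-2w(u)\bigr).
\end{align*}
It remains to check that $\EE[w'(v)w'(z)]\le w(v)w(z)$ for each $z\in R'(v)$. If $z\notin N^+(u)$, then $w'(z)=w(z)$ and equality holds. If $z\in N^+(u)$, then $w'(v)w'(z)=0$ unless the visit does nothing, because $J$ never contains both of the adjacent vertices $v$ and $z$. So the inequality holds in this case too.
\end{proof}

\subsection{Many sweeps against an adversary}

Now suppose that sweeps are made one after another. Each admissible pair $(T,p)$ may depend on all that has happened before, and it comes with a \emph{stage} in $\set{0,\ldots,\ell}$ for each vertex of $T$. In place of chance, Painter decides the outcome of each visit, choosing among the outcomes of positive probability.

For $U\subseteq V$ and a stage $i$, consider all visits made so far to vertices $u\in U$ that had stage $i$ at the time. Let $P(U,i)$ be the sum of $p(u)$ over these visits, and let $C(U,i)$ be the number of them in which $u$ was colored.

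\begin{lem}\label{ManySweeps}
Suppose $G$ has no isolated vertex and has maximum degree at most $\Delta$. Put $\Lambda\DefinedAs16(\ell+1)\Delta^6$. Painter can choose the outcomes so that, after every sweep,
\[
P(U,i)\le8C(U,i)+\parens{8+4\beta\card{U}}\ln\Lambda
\]
for every stage $i$ and every set $U$ of the form $\set{v}$ or $N(v)$.
\end{lem}
\begin{proof}
We attach two positive quantities to each such pair $(U,i)$. During a sweep of $(T,p)$, put
\[
\mu\DefinedAs\frac{1}{2\beta\card{U}}\sum_u y(u),
\]
where $u$ runs over the vertices of $U\cap T$ with stage $i$. Let $\mu_0$ be the value of $\mu$ at the start of that sweep. By Lemma \ref{Sweep}(2), we have $0\le\mu\le\frac12$. Let $F(U,i)$ be the product of $(1-\mu)/(1-\mu_0)$ over the sweeps so far, using the final value of $\mu$ for each finished sweep and the present value for the current one. Next, let $W(U,i)$ be the sum of $w(u)$ over the visits counted in $P(U,i)$, each weight being taken at the time of the visit, and put
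\[
F^*(U,i)\DefinedAs e^{W(U,i)/2}\,2^{-C(U,i)}.
\]

Both quantities start at $1$ and change only during visits. By Lemma \ref{Sweep}(4), a visit with a random outcome does not increase $F(U,i)$ in expectation. A visit to $u$ either leaves $F^*(U,i)$ alone or multiplies it by a factor with expectation $e^{w(u)/2}(1-w(u)/2)\le1$.

For $v\in V$, let $x(v)$ be $1/\Lambda$ times the sum of the $4(\ell+1)$ quantities $F(U,i)$ and $F^*(U,i)$ with $U\in\set{\set{v},N(v)}$ and $0\le i\le\ell$. Let $\Gamma$ join distinct vertices at distance at most $6$ in $G$. Its maximum degree is at most $\Delta\sum_{j=0}^5(\Delta-1)^j\le\Delta^6$. At the start $x$ is the constant $1/(4\Delta^6)$, which is safe by Lemma \ref{Safe}(1). By Lemma \ref{Sweep}(3), a visit to $u$ changes $x$ only within distance $3$ of $u$, and the vertices there form a clique of $\Gamma$. So, by Lemma \ref{Safe}(3), Painter can always choose an outcome that keeps $x$ safe. By Lemma \ref{Safe}(2), every $F(U,i)$ and $F^*(U,i)$ then stays below $\Lambda$.

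Consider the end of a sweep. From $F^*(U,i)<\Lambda$ we get $W(U,i)\le2C(U,i)+2\ln\Lambda$. Since $1-\mu\ge e^{-2\mu}$ and $1-\mu_0\le e^{-\mu_0}$, from $F(U,i)<\Lambda$ we get $\sum\mu_0\le2\sum\mu+\ln\Lambda$, where both sums are over the sweeps so far. Multiplying by $2\beta\card{U}$ and applying parts (1) and (2) of Lemma \ref{Sweep} yields
\[
\tfrac12P(U,i)\le2W(U,i)+2\beta\card{U}\ln\Lambda.
\]
Substituting the bound on $W(U,i)$ finishes the proof.
\end{proof}

\section{Online choosability of fractionally colorable graphs}

Painter will select a sparse set by the Main Lemma and then sweep it. If she used one value of $p$ throughout, then Lemma \ref{ManySweeps} would let a vertex survive about $(\ln\Delta)/p$ selections. To save this logarithm, she repeatedly doubles $p$ at vertices that have been unlucky. Their neighbors pay for this in the ledger, and they can afford it because few vertices in any neighborhood are unlucky.

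\begin{thm}\label{Upper}
There is $\Delta_0$ such that the following holds whenever $\Delta\ge\Delta_0$ and $1\le r\le\Delta/(\ln\Delta)^{20}$. Every graph $G$ with maximum degree at most $\Delta$ and $\chi_f(G)\le r$ satisfies
\[
\chi_{OL}(G)\le3000\sqrt{\frac{r\ln(2r)\,\Delta}{\ln\Delta}}.
\]
\end{thm}
\begin{proof}
An isolated vertex can be colored when it is first presented, so we assume that there are none. Put $\lambda\DefinedAs\ln\Delta$ and $t\DefinedAs\Delta/r$, so that $t\ge\lambda^{20}$. Define
\[
K\DefinedAs\ceil{\frac{\ln t}{10\ln(2r)}},\qquad\ell\DefinedAs\ceil{\log_2\lambda},\qquad\beta\DefinedAs\lambda^{-5},\qquad p_i\DefinedAs2^i\sqrt{\frac Kt},\qquad\sigma\DefinedAs\frac{4p_0}{K}.
\]
For large $\Delta_0$ we have $1\le K\le\lambda$ and $\lambda\le2^\ell\le2\lambda$, and the number $\Lambda$ of Lemma \ref{ManySweeps} satisfies $\ln\Lambda\le7\lambda$. Also $(2r)^{K-1}\le t^{1/10}$, so
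\begin{equation}\label{Cap}
p_\ell(2r)^{K-1}\le2\lambda^{3/2}t^{-2/5}\le2\lambda^{-13/2}\le\beta\le\tfrac12.
\end{equation}

Painter keeps a ledger $Q$, initially zero, and a stage for each vertex, initially $0$. When Lister presents $S$, she takes the following steps.
\begin{enumerate}
\item For each edge $uv$ of $G[S]$, where $v$ has stage $i$ and $u$ has stage $j$, she adds to $Q$ the matrix of the quadratic form
\begin{equation}\label{EdgeForm}
2\sigma\parens{2^{j-i/2}z(v)-2^{i-j/2}z(u)}^2,
\end{equation}
unless she has already added it for this edge with its ends at these stages. The form does not depend on which end is called $v$.
\item She puts $s(v)\DefinedAs2^i\sigma$ for each $v\in S$ of stage $i$. She takes an $s$-sparse set $T$ from the Main Lemma, with an order witnessing this, and replaces $Q$ by $Q-I_S+4rI_T$. The vertices of $T$ are \emph{selected}.
\item She puts $p(v)\DefinedAs p_i$ for each $v\in T$ of stage $i$, and sweeps $(T,p)$ as in Lemma \ref{ManySweeps}. The vertices colored in the sweep are her answer to $S$.
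\item Each uncolored vertex of stage $i<\ell$ that has now been selected $\ceil{64/p_i}$ times at stage $i$ moves to stage $i+1$.
\end{enumerate}
The matrix of \eqref{EdgeForm} is a ledger, and its $uv$ entry is $-2\sigma2^{(i+j)/2}=-2\sqrt{s(u)s(v)}$. A sum of ledgers is a ledger, and step 2 changes only the diagonal, so the Main Lemma does apply in step 2. Since $p=Ks/4$ on $T$, sparseness and \eqref{Cap} show that $(T,p)$ is admissible in step 3.

Let the game run with no limit on presentations. Fix a vertex $v$ and the end of any round. We bound the numbers $\sel(v)$ and $\pres(v)$ of times that $v$ has been selected and presented.

Lemma \ref{ManySweeps} gives $P(\set{v},\ell)\le8+70\lambda\le80\lambda$. So $v$ has been selected at most $80\lambda/p_\ell\le80/p_0$ times at stage $\ell$. At each stage $i<\ell$ it has been selected at most $\ceil{64/p_i}\le65/p_i$ times. Hence
\begin{equation}\label{Selections}
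\sel(v)\le\frac{130}{p_0}+\frac{80}{p_0}=\frac{210}{p_0}.
\end{equation}

Let $n_j$ be the number of neighbors of $v$, colored or not, that have reached stage $j$, and put $\xi\DefinedAs7\lambda(8+4\beta\Delta)$. Each neighbor that has reached stage $j+1$ has contributed at least $64$ to $P(N(v),j)$, while $C(N(v),j)\le n_j$. So Lemma \ref{ManySweeps} gives $64n_{j+1}\le8n_j+\xi$ for $j<\ell$. As $n_0\le\Delta$, induction yields $n_j\le8^{-j}\Delta+\xi$. Therefore, for large $\Delta_0$,
\begin{equation}\label{Neighbors}
\sum_{j=0}^{\ell}4^jn_j\le2\Delta+6\lambda^2\xi=2\Delta+336\lambda^3+\frac{168\Delta}{\lambda^2}\le3\Delta.
\end{equation}

The form \eqref{EdgeForm} contributes $2\sigma4^j2^{-i}$ to $Q_{vv}$. It is added at most once for each triple $(u,i,j)$, and only if the neighbor $u$ has reached stage $j$. Summing over $i$ and using \eqref{Neighbors}, we see that step 1 has added at most $4\sigma\sum_j4^jn_j\le12\sigma\Delta$ to $Q_{vv}$ in all. Thus
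\[
0\le Q_{vv}\le12\sigma\Delta-\pres(v)+4r\sel(v).
\]
With \eqref{Selections}, this gives
\[
\pres(v)\le\frac{48p_0\Delta}{K}+\frac{840r}{p_0}=888\sqrt{\frac{r\Delta}{K}}.
\]

Let $k$ be the integer part of the right side. No vertex can be presented more than $k$ times, however Lister plays. So a vertex that has been presented $k$ times is colored, since otherwise he could present it again. Hence $\chi_{OL}(G)\le k$. Finally, $\ln\Delta=\ln t+\ln r\le11K\ln(2r)$ and $888\sqrt{11}<3000$.
\end{proof}

\section{Bipartite graphs with large online choice number}

On a complete bipartite graph, Lister can force Painter to abandon one of two sets in every round. A sparse expander forces almost the same choice, at a much smaller cost in degree. The expanders we need come from the usual counting argument.

\begin{lem}\label{Expander}
Let $0<\eta<1$, and let $n$ and $D$ be positive integers with $D>\frac2\eta\ln\frac e\eta$. There is a bipartite graph with both sides of size $n$ and maximum degree at most $D$ in which every independent set has fewer than $\eta n$ vertices on at least one side.
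\end{lem}
\begin{proof}
Take the union of $D$ independent, uniformly random perfect matchings between the sides, and put $a\DefinedAs\ceil{\eta n}$. Given two sets of size $a$ on opposite sides, one matching has no edge between them with probability at most $(1-a/n)^a\le e^{-\eta a}$. There are $\binom na^2\le(e/\eta)^{2a}$ such pairs of sets. So the expected number of pairs joined by no edge is at most $(e/\eta)^{2a}e^{-\eta aD}<1$.
\end{proof}

\begin{thm}\label{Lower}
For every $k\ge1$, there is a bipartite graph with maximum degree at most $54k^2\ln(4ek)$ that is not online $k$-choosable.
\end{thm}
\begin{proof}
Put $\eta\DefinedAs\frac1{4k}$ and $D\DefinedAs\floor{8k\ln(4ek)}+1$. We define bipartite graphs $H_i$ with $2^i$ vertices on each side. Let $H_0$ have one vertex on each side and no edge. To form $H_i$, take disjoint copies $H'$ and $H''$ of $H_{i-1}$, called its \emph{halves}, with sides $A',B'$ and $A'',B''$. Put a graph from Lemma \ref{Expander} between $A'$ and $B''$. The sides of $H_i$ are $A'\cup A''$ and $B'\cup B''$. The graph $H_{6k}$ has maximum degree at most $6kD\le54k^2\ln(4ek)$, and we show how Lister wins on it.

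For a copy $H$ of $H_i$ arising in the construction, let its \emph{damage} $\delta(H)$ be the number of colored vertices in $H$ divided by $2^i$. For $i\ge1$, this is the average of the damages of its halves. If $\delta(H)<1$, then each side of $H$ has an uncolored vertex.

Lister keeps a current copy $H$, at first the whole graph. Until $2k-1$ rounds have been played, he repeatedly moves to a half of $H$, as follows.
\begin{itemize}
\item If some half has damage at most $\delta(H)-\eta$, then he moves to it without playing a round.
\item Otherwise both halves have damage less than $\delta(H)+\eta$. He presents all uncolored vertices of $A'\cup B''$. By Lemma \ref{Expander}, Painter colors fewer than $\eta\card{A'}$ vertices in one of $A'$ and $B''$. He moves to the half containing that set.
\end{itemize}
A move of the first kind lowers the current damage by at least $\eta$, and a move of the second kind raises it by less than $2\eta$. The damage starts at $0$ and is never negative. So, when $m$ rounds have been played, the current damage is at most $2\eta m$ and Lister has made at most $3m$ moves. For $m\le2k-2$, it follows that $H$ still has halves, and that $\delta(H)+\eta<1$. In particular, the sets he presents are nonempty.

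After round $2k-1$, the current copy $H$ has damage at most $2\eta(2k-1)<1$. Pick an uncolored vertex on each side of $H$. In every round, Lister presented all uncolored vertices on one side of the half to which he then moved. That half contains $H$, so one of our two vertices was presented. Hence one of them has been presented at least $k$ times and is still uncolored.
\end{proof}

\begin{thm}\label{Order}
For each fixed $r\ge2$, we have $\pnt_r(\Delta)=\Theta\parens{\sqrt{\Delta/\ln\Delta}}$.
\end{thm}
\begin{proof}
Let $\Delta$ be large in terms of $r$, and put $k\DefinedAs\floor{\frac16\sqrt{\Delta/\ln\Delta}}$. Then $\ln(4ek)\le\frac23\ln\Delta$, so $54k^2\ln(4ek)\le\Delta$. Theorems \ref{Lower} and \ref{Upper} now give
\[
\frac16\sqrt{\frac{\Delta}{\ln\Delta}}<k+1\le\pnt_2(\Delta)\le\pnt_r(\Delta)\le3000\sqrt{r\ln(2r)}\,\sqrt{\frac{\Delta}{\ln\Delta}}.\qedhere
\]
\end{proof}

\end{document}
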